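\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\def\CC{{\mathbb C}}
\def\DD{{\mathbb D}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\epsilon}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\BOX}{\rule{2mm}{2mm}}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newtheorem{lemma}{LEMMA}[section]
\newtheorem{theorem}[lemma]{THEOREM}
\newtheorem{prop}[lemma]{PROPOSITION}
\newtheorem{cor}[lemma]{COROLLARY}
\newtheorem{defn}[lemma]{DEFINITION}
\numberwithin{equation}{section}

\begin{document}

\title{The Kobayashi pseudometric of log canonical pairs\\ with nef anticanonical divisor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

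\section{Introduction}

Lu \cite{Lu} and Campana \cite{Ca04} isolated the special varieties as those that admit no fibration onto a positive dimensional orbifold of general type. One of their aims was to describe in algebraic terms the varieties whose Kobayashi pseudodistance vanishes identically. Lu was particularly concerned with open varieties, where the Kodaira dimension and the fundamental group already fail to do this for surfaces. The expected answer is that the pseudodistance of a smooth orbifold vanishes if and only if the orbifold is special \cite{Ca11}.

Mori's program builds special orbifolds from two kinds of pieces, the fibers of orbifold Iitaka fibrations and those of Mori fibrations. On a suitable model, each piece is a log canonical pair $(Y,B)$ with $-(K_Y+B)$ nef. This model is usually singular. To be of use on the original variety, a holomorphic disc in $Y$ has to miss the reduced part of $B$, meet the rest of $B$ with the right multiplicities, and miss a given subset of codimension two. In this paper we construct arbitrarily large discs of this kind on every such pair.\\

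Let $\DD_R$ be the disc of radius $R$ about $0\in\CC$ and let $\DD=\DD_1$.

\begin{defn}
A connected complex manifold $U$ has the {\bf interpolation property} if for all $R>0$ and $N\ge1$, all distinct points $a_1,\dots,a_k\in\DD_R$ and all holomorphic germs $g_j:(\CC,0)\to U$, there is a holomorphic map $f:\DD_R\to U$ with
$$f(z)=g_j(z-a_j)+O((z-a_j)^N),\qquad j=1,\dots,k.$$
\end{defn}

Letting $R\to\infty$ with two values prescribed, or with one tangent vector prescribed, we see that this property forces both the Kobayashi pseudodistance $d_U$ and the Kobayashi--Royden pseudometric to vanish identically. Our main theorem, proved in Section~4, is the following.

\begin{theorem}\label{main}
Let $Y$ be a normal projective variety or a compact K\"ahler manifold, and let $D$ be a reduced divisor on $Y$. Suppose that $(Y,D)$ is log canonical and that $-(K_Y+D)$ is nef. Let $Z\subset Y$ be any closed analytic subset of codimension at least two containing the singular locus. Then
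$$U=Y\smallsetminus(D\cup Z)$$
has the interpolation property. In particular $d_U\equiv0$.
\end{theorem}

Lu showed in \cite{Lu} that a projective log manifold with nef log anticanonical bundle is special. Theorem~\ref{main} gives the analytic conclusion that this predicts. Because singularities are allowed, it also gives the following (see Corollary~\ref{kzero}).

\begin{theorem}\label{intro0}
The Kobayashi pseudodistance of a smooth quasiprojective variety of numerical log Kodaira dimension zero vanishes identically. The same holds for a variety of log Kodaira dimension zero that has a good minimal model.
\end{theorem}

Good minimal models exist in dimension at most three \cite{KMM}, and their existence in all dimensions has been announced in \cite{OA3}. Granting this, the pseudodistance vanishes on every variety of log Kodaira dimension zero. Theorem~\ref{main} does not depend on that announcement. Its version for orbifolds with finite as well as infinite multiplicities is Theorem~\ref{orb}. We do {\em not} prove the conjecture for all special varieties. What remains to be done is explained in Section~6.\\

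Earlier vanishing results that we know of start from a supply of rational curves, elliptic curves or tori, on the variety or on its deformations. For surfaces see Buzzard--Lu \cite{BL}, for hyperk\"ahler manifolds Kamenova--Lu--Verbitsky \cite{KLV}, and for rationally connected manifolds Campana--Winkelmann \cite{CW}. The stronger Oka property has recently been obtained for K3 surfaces \cite{OA2}, and for rationally connected manifolds and complements of smooth hypersurfaces of degree at most $n+1$ in $\PP^n$ \cite{ADGWX}. Chen and Tseng \cite{CT} construct orbifold rational curves when $K_Y+B$ is not pseudoeffective. On the other hand, Wu and Zhou \cite{WZ} found blowups of abelian varieties that are not dominable by $\CC^n$. So the conclusion of Theorem~\ref{main} cannot be strengthened to dominability, or to the Oka property.

Our method is variational, and the closest earlier work is the proof in \cite{OA1} that compact hyperbolic K\"ahler manifolds have ample canonical bundle. We take two ideas from there. One is to compute the second variation at an extremal disc in a frame that is unitary on the boundary circle. The other is to get boundary regularity by shrinking the disc. See \cite{Iw,LSWZ} for further accounts; as \cite{Iw} points out, a similar use of frames occurs in the analytic construction of rational curves by Du, Guo and Xie.

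Three further ingredients are needed here. First, discs in $U$ can bubble and escape to the boundary. We prevent this by penalizing the Green energy of their area measure, whose second variation is bounded above by a boundary term (Lemma~\ref{levi}). Second, we move the interpolation points rather than the prescribed values, so that the variation needed is controlled by the derivative of the disc itself (Theorem~\ref{analytic}). Third, the complete metrics at our disposal have uncontrolled Ricci curvature near $Z$. We absorb this in a barrier function, which can be made small because $Z$ has codimension two (Proposition~\ref{metric}).

\section{Holomorphic discs and their second variation}

For a real $(1,1)$-form $\theta=i\sum\theta_{j\bar k}dx^j\wedge d\bar x^k$ and a vector $s$, put $\theta(s)=\sum\theta_{j\bar k}s^j\bar s^k$. On a K\"ahler manifold $(U,\omega)$ of dimension $n$ we write $|s|^2=\omega(s)$ and $\Delta=\tr_\omega\ddb$.

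Let $\nu$ be the area measure of total mass one on $\DD$. We write $\oint$ for the mean over the unit circle, $P$ for the Poisson integral, and
$$\cG a(z)=2\int\log\Big|\frac{1-\bar zw}{z-w}\Big|\,a(w)\,d\nu(w).$$
Suppose that $u$ is continuous on $\overline\DD$ and smooth on $\DD$, with $u_{z\bar z}\in L^q$ for some $q>1$. Green's formula gives $Pu-u=\cG(u_{z\bar z})$ and
\begin{align}
\oint u-\int u\,d\nu&=\int(1-|z|^2)\,u_{z\bar z}\,d\nu,\label{g1}\\
\int u_{z\bar z}\,d\nu&=\lim_{r\to1}\frac1{2(1-r)}\oint\big(u(\zeta)-u(r\zeta)\big).\label{g2}
\end{align}
To a holomorphic map $f:\DD\to U$ we attach three numbers in $[0,\infty]$:
$$T(f)=\int(1-|z|^2)|f'|^2d\nu,\qquad A(f)=\int|f'|^2d\nu,\qquad
I(f)=\int\cG(|f'|^2)\,|f'|^2d\nu .$$
We call $I(f)$ the {\bf Green energy} of $f$. We will use the following known facts.

\begin{itemize}
\item[(F1)] For $q>2$, the maps $\overline\DD\to U$ of class $W^{1,q}$ that are holomorphic on $\DD$ form a complex Banach manifold. Its tangent space at $f$ is the space of holomorphic $W^{1,q}$ sections of $f^*T_U$ \cite[Theorem~1.1]{Fo1}.
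\item[(F2)] If $f$ is such a map then, after decreasing $q>2$ if necessary, $f^*T_U$ has a holomorphic $W^{1,q}$ frame over $\overline\DD$ that is orthonormal at each point of the unit circle \cite[\S4]{OA1}, see also \cite{Iw}. This is a form of the Wiener--Masani factorization theorem.
\item[(F3)] If $\omega$ has bounded curvature, there are $c,C>0$ such that
$$|f'(z)|^2\le Cr^{-2}\int_{|w-z|<r}|f'|^2d\nu$$
whenever the integral is less than $c$. This follows from Bochner's inequality $(|f'|^2)_{z\bar z}\ge-C|f'|^4$ and the mean value inequality of \cite[\S4.3]{MS}.
\end{itemize}

\begin{lemma}\label{levi}
Let $f_t$ be a holomorphic curve in the Banach manifold of {\rm (F1)}, with $f_0=f$ and $\partial_tf_t|_{t=0}=s$. Then at $t=0$,
$$T_{t\bar t}=\oint|s|^2-\int|s|^2d\nu,\qquad
A_{t\bar t}=\int(|s|^2)_{z\bar z}\,d\nu,\qquad
I_{t\bar t}\le2\oint m|s|^2,$$
where $m\ge0$ is a function on the circle that depends only on $f$, and $\oint m=A(f)$.
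\end{lemma}

\pf The map $t\mapsto|f_t'|^2$ is smooth with values in $L^{q/2}$. On this space $T$ and $A$ are bounded linear forms and $I$ is a bounded quadratic form. Pulling back a local potential of $\omega$ by $(z,t)\mapsto f_t(z)$, we find
$$\partial_t|f_t'|^2=\kappa_z,\qquad \partial_t\partial_{\bar t}|f_t'|^2=(|s|^2)_{z\bar z},\qquad\text{where }\kappa=\langle s,f'\rangle .$$
With (\ref{g1}) this gives the first two formulas.

For the third, put $V=\cG(\kappa_z)$, which lies in $W^{2,q/2}$ and vanishes on the circle. Then
$$\tfrac12I_{t\bar t}=\int\overline V\kappa_z\,d\nu+\int|f'|^2\big(P(|s|^2)-|s|^2\big)d\nu .$$
Integration by parts shows that the first integral equals $-\int\overline{V_{\bar z}}\,\kappa\,d\nu$. Since $\kappa_z=-V_{z\bar z}$, it also equals $\int|V_{\bar z}|^2d\nu$. By the Cauchy--Schwarz inequality it is therefore at most
$$\int|\kappa|^2d\nu\le\int|s|^2|f'|^2d\nu .$$
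Hence $\frac12I_{t\bar t}\le\int|f'|^2P(|s|^2)\,d\nu$. We take for $m$ the integral of the Poisson kernel against $|f'|^2d\nu$. $\BOX$\\

In particular $(|s|^2)_{z\bar z}\in L^{q/2}$ for every holomorphic $W^{1,q}$ section $s$. The next lemma is essentially in \cite{OA1,Iw}.

\begin{lemma}\label{trace}
{\rm (1)} If $\Theta$ is a finite Blaschke product, then
$$\int(|\Theta s|^2)_{z\bar z}\,d\nu=\int(|s|^2)_{z\bar z}\,d\nu+\oint|\Theta'||s|^2 .$$
{\rm (2)} If $G$ is the Gram matrix of a frame as in {\rm (F2)}, then
$$(\log\det G)_{z\bar z}=-\Ric(f'),\qquad \int(\tr G)_{z\bar z}\,d\nu=-\int\Ric(f')\,d\nu .$$
\end{lemma}

\pf For (1), apply (\ref{g2}) to $(|\Theta|^2-1)|s|^2$ and use
$1-|\Theta(r\zeta)|^2=2(1-r)|\Theta'(\zeta)|+o(1-r)$.

The first formula of (2) is the definition of the Ricci form. The function $u=\tr G-n-\log\det G$ satisfies $0\le u\le C|G-{\rm Id}|^2$. As $G={\rm Id}$ on the circle,
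$$\oint u(r\zeta)\le C(1-r)\int_{|z|>r}|\nabla G|^2d\nu=o(1-r).$$
So $\int u_{z\bar z}\,d\nu=0$ by (\ref{g2}), which is the second formula. $\BOX$

\section{Interpolation on complete K\"ahler manifolds}

Fix integers $k\ge1$ and $N\ge2$. Let $\cP$ be the set of tuples $p=(z_j,\sigma_j)_{j=1}^k$, where $z_1=0,z_2,\dots,z_k$ are distinct points of $\DD$ and each $\sigma_j$ is a polynomial of degree less than $N$ with $\sigma_j(0)=0$ and $\sigma_j'(0)\neq0$. It is a connected open subset of a vector space, whose coordinates we denote by $p^1,\dots,p^d$.

Given germs $g_j:(\CC,0)\to U$, we call a pair $(p,f)$ {\bf admissible} if $f:\DD\to U$ is holomorphic and
\begin{equation}\label{adm}
f(z)=g_j(\sigma_j(z-z_j))+O((z-z_j)^N),\qquad j=1,\dots,k.
\end{equation}

\begin{lemma}\label{start}
Let $U$ be a connected complex manifold, let $g_j$ be germs in $U$, and let $a_1=0,a_2,\dots,a_k\in\DD_R$ be distinct.
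\begin{itemize}
\item[\rm (I)] There is an admissible pair $(p_0,f_0)$ with $f_0$ holomorphic near $\overline\DD$.
\item[\rm (II)] There is a closed ball $\cB\subset\cP$ such that, if some admissible pair has $p\in\cB$, then some holomorphic map $\DD_R\to U$ equals $g_j(z-a_j)+O((z-a_j)^N)$ for all $j$.
\end{itemize}
\end{lemma}

\pf (I) Place translates of the germs on small disjoint closed discs centered on the real axis. Join consecutive discs by segments and extend the map continuously over these. Mergelyan's theorem for maps to manifolds \cite{Fo2} gives a holomorphic map to $U$ from a neighborhood of this compact set, with the same $N$-jets at the centers. Compose it with a Riemann map of a simply connected neighborhood that sends $0$ to the first center, and shrink the disc slightly.

(II) For $p\in\cP$, let $\psi_p$ be the polynomial of degree less than $kN$ with
$$\psi_p(z)=z_j+\sigma_j^{-1}(z-a_j)+O((z-a_j)^N)\quad\text{for all }j .$$
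It depends continuously on $p$. At the point given by $z_j=a_j/2R$ and $\sigma_j(z)=2Rz$, it is $z/2R$. So $\psi_p(\DD_R)\subset\DD$ for $p$ in a small ball $\cB$ about this point, and $f\circ\psi_p$ is the required map. $\BOX$\\

The problem is thus to move from $p_0$ to $\cB$. We do this under the following curvature condition.

\begin{defn}
Let $\eps>0$. An {\bf $\eps$-structure} on $U$ consists of a complete K\"ahler metric $\omega$ of bounded curvature and two smooth functions $\ell,\beta\ge0$, with $\ddb\beta$ bounded, such that
\begin{equation}\label{str}
\Ric(\omega)+\ddb\ell\ge-\eps\omega,\qquad \ell\le1+\eps\beta,\qquad \Delta\beta\le\eps\beta .
\end{equation}
\end{defn}

Let $f:\DD\to U$ be holomorphic with $A(f)<\infty$. Since $|(\beta\circ f)_{z\bar z}|\le C|f'|^2$, the limit $b(f)=\lim_{r\to1}\oint\beta(f(r\zeta))$ exists, and
\begin{equation}\label{bcont}
\Big|b(f)-\oint\beta(f(r\zeta))\Big|\le C\,A(f)\log\frac1r .
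\end{equation}
We define the {\bf energy} of $f$ to be
$$\cE(f)=1+T(f)+b(f).$$

\begin{theorem}\label{analytic}
Let $p_0\in\cP$ and let $\cB\subset\cP$ be a closed ball. There is a constant $C_*$, depending only on $n,k,N,p_0$ and $\cB$, with the following property. Suppose that an $n$-dimensional manifold $U$ has an $\eps$-structure and an admissible pair $(p_0,f_0)$, with $f_0$ holomorphic near $\overline\DD$ and
$$\eps\,C_*\,\cE(f_0)\le1 .$$
Then there is an admissible pair $(p,f)$ with $p\in\cB$.
\end{theorem}

\pf Choose a smoothly bounded domain $W\Subset\cP$ containing $p_0$ and $\cB$. Throughout the proof, $C_1,C_2,\dots$ depend only on $n,k,N$ and $W$. Let $\Lambda>0$ be another such constant, to be fixed at the end. Let $v$ be the continuous function on $\cP$ that is $1$ on $\cB$, is $0$ outside $W$, and solves
\begin{equation}\label{weight}
\sum_{\alpha=1}^d\frac{\partial^2v}{\partial p^\alpha\partial\bar p^\alpha}=\Lambda v\quad\text{on }W\smallsetminus\cB .
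\end{equation}
By the maximum principle, $0<v\le1$ on $W$. We set $C_*=2/v(p_0)^2$ and assume, for a contradiction, that no admissible pair has $p\in\cB$.\\

\noindent{\em Step 1: An extremal pair.}
Put $J=A+I$. For $\eta\ge0$, let $M_\eta$ be the supremum of
$$\Phi_\eta(p,f)=\frac{v(p)^2}{\cE(f)}-\eta J(f)$$
over the admissible pairs with $J(f)<\infty$. Then $v(p_0)^2/\cE(f_0)\le M_0\le1$, and $M_\eta\to M_0$ as $\eta\to0$. We only consider $\eta>0$ for which $M_\eta>M_0/2$.

Along a maximizing sequence we may assume that $J\le1/\eta$ and $p\in W$. For $z$ in a compact subset of $\DD$ and $r$ small, the logarithmic pole of the kernel of $\cG$ gives
$$\log\frac1r\cdot\Big(\int_{|w-z|<r}|f'|^2d\nu\Big)^2\le I(f)\le\frac1\eta .$$
By (F3), the derivatives are locally uniformly bounded. As $f(0)=g_1(0)$ and $\omega$ is complete, a subsequence converges locally uniformly to an admissible pair $(p,f)$. Under this convergence $T$, $A$ and $I$ are lower semicontinuous by Fatou's lemma, and $b$ is continuous by (\ref{bcont}). Hence $\Phi_\eta(p,f)=M_\eta$.

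From now on $v$, $\cE$, $A$ and $J$ also denote their values at this pair. Since $v^2/\cE\ge M_0/2$, we have $p\in W\smallsetminus\cB$, $v^2\ge M_0/2$ and $\cE\le2/M_0\le C_*\cE(f_0)$. Thus
\begin{equation}\label{small}
\eps\cE\le1 .
\end{equation}
Moreover $\eta J\le M_0-M_\eta$. So if we put $\eta'=\eta\cE^2/v^2$, then
\begin{equation}\label{eta}
\eta'(1+A)\to0\quad\text{as }\eta\to0 .
\end{equation}

\noindent{\em Step 2: Regularity at the boundary.}
In this step $\eta$ is fixed. For $r<1$ close to $1$, the map $f^r(z)=f(rz)$ is admissible for the parameter $(z_j/r,\sigma_j(r\,\cdot))$, at which the weight is $v+O(1-r)$. We have $T(f^r)\le T(f)$. We also have $I(f^r)\le I(f)$, because Green functions increase with the domain, and $b(f^r)\le b(f)+O(1-r)$ by (\ref{bcont}). The maximality of $(p,f)$ therefore gives
$$\int_{|z|>r}|f'|^2d\nu=A(f)-A(f^r)=O(1-r).$$
By (F3), $|f'(z)|=O((1-|z|)^{-1/2})$. Since $\omega$ is complete, $f$ extends to a H\"older continuous map $\overline\DD\to U$. The integral of $|f'|^3$ over the annulus $2^{-j-1}<1-|z|<2^{-j}$ is $O(2^{-j/2})$, so $f$ is of class $W^{1,3}$. Let $e_1,\dots,e_n$ be a frame as in (F2), with Gram matrix $G$.\\

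\noindent{\em Step 3: The second variation.}
In local charts of $U$, condition (\ref{adm}) is a finite system of holomorphic equations on the product of $\cP$ with the Banach manifold of (F1). Its differential in $f$ is surjective, since polynomial combinations of the $e_i$ have arbitrary jets at the $z_j$. So the admissible pairs form a complex submanifold near $(p,f)$.

Differentiating (\ref{adm}), we see that $(\dot p,s)$ is tangent to this submanifold if and only if, for every $j$,
$$s=-\dot z_jf'+g_j'(\sigma_j)\,\dot\sigma_j+O((z-z_j)^N),$$
where $\sigma_j$ and $\dot\sigma_j$ are evaluated at $z-z_j$. Now $f'=g_j'(\sigma_j)\sigma_j'+O((z-z_j)^{N-1})$ and $\dot\sigma_j(0)=0$. The condition can therefore be written
\begin{equation}\label{tangent}
s=\xi_jf'+O((z-z_j)^N),\qquad \xi_j(z)=\frac{\dot\sigma_j(z-z_j)}{\sigma_j'(z-z_j)}-\dot z_j .
\end{equation}

Take a holomorphic curve of admissible pairs with tangent vector $(\dot p,s)$. Along it,
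$$\Big(\frac{v^2}{\cE}\Big)_{t\bar t}
=\frac{2vv_{t\bar t}}{\cE}-\frac{v^2\cE_{t\bar t}}{\cE^2}+\frac2{\cE}\Big|v_t-\frac{v\cE_t}{\cE}\Big|^2 .$$
As $(\Phi_\eta)_{t\bar t}\le0$, this gives $2\cE v_{t\bar t}/v\le\cE_{t\bar t}+\eta'J_{t\bar t}$. Define a Hermitian form on the holomorphic $W^{1,q}$ sections of $f^*T_U$ by
$$\cH(s)=\oint\big(|s|^2+\ddb\beta(s)\big)+\eta'\Big(2\oint m|s|^2+\int(|s|^2)_{z\bar z}\,d\nu\Big).$$
By Lemma~\ref{levi}, every $(\dot p,s)$ satisfying (\ref{tangent}) satisfies
\begin{equation}\label{second}
\int|s|^2d\nu+2\cE\,\frac{\ddb v(\dot p)}{v}\le\cH(s).
\end{equation}
By Lemma~\ref{trace}(1), for every finite Blaschke product $\Theta$,
\begin{equation}\label{blaschke}
\cH(\Theta s)=\cH(s)+\eta'\oint|\Theta'||s|^2 .
\end{equation}

\noindent{\em Step 4: Bounds for $\cH$ and for the frame.}
Let $Q$ be the Blaschke product of degree $kN$ with a zero of order $N$ at each $z_j$. For any section $s$, the pair $(0,Qs)$ satisfies (\ref{tangent}). Hence
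\begin{equation}\label{stable}
0\le\int|Qs|^2d\nu\le\cH(Qs).
\end{equation}
By (\ref{blaschke}) and Lemma~\ref{trace}(2),
$$\sum_i\cH(Qe_i)=n+\oint(\Delta\beta)\circ f+\eta'\Big(2nA-\int\Ric(f')\,d\nu+nkN\Big).$$
The second term is at most $\eps b(f)\le1$, by (\ref{str}) and (\ref{small}). The third tends to zero with $\eta$, by (\ref{eta}) and the boundedness of the curvature. We now fix $\eta$ so small that the sum is at most $n+2$ and that $\eta'kN\le1$.

It follows that $\cH(Qz^le_i)\le n+3$ for $0\le l<kN$. By (\ref{stable}) the form $s\mapsto\cH(Qs)$ is positive semidefinite, so its square root is a seminorm. If $c=(c_1,\dots,c_n)$ are polynomials of degree less than $kN$, and $\|c\|$ is the Euclidean norm of their coefficients, we obtain
\begin{equation}\label{upper}
\cH\Big(\sum c_ie_i\Big)\le\cH\Big(Q\sum c_ie_i\Big)\le C_1\|c\|^2 .
\end{equation}

Also, (\ref{stable}) gives $\int|Q|^2\tr G\,d\nu\le n+2$. Since $\log^+\tr G\le|Q|^2\tr G-\log|Q|^2$, we get
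\begin{equation}\label{trG}
\int\log^+\tr G\,d\nu\le C_2 .
\end{equation}
On the other hand, $\log\det G$ vanishes on the circle, and (\ref{str}) gives
$$(\log\det G)_{z\bar z}=-\Ric(f')\le\eps|f'|^2+(\ell\circ f)_{z\bar z}.$$
Using (\ref{g1}), the inequalities $0\le\ell\le1+\eps\beta$, and (\ref{small}), we find
$$\int\log\det G\,d\nu\ge-\eps T(f)-\oint\ell\circ f\ge-2 .$$
As $\log^+(1/\det G)\le n\log^+\tr G-\log\det G$, this yields
\begin{equation}\label{detG}
\int\log^+\frac1{\det G}\,d\nu\le C_3 .
\end{equation}

\noindent{\em Step 5: Moving the parameter.}
Write $f'=\sum y_ie_i$ with $y:\DD\to\CC^n$ holomorphic. The least eigenvalue of $G$ is at least $\det G/(\tr G)^{n-1}$, so that
$$\log^+\frac{|y|^2}{\cE}\le\log^+\frac{|f'|^2}{\cE}+(n-1)\log^+\tr G+\log^+\frac1{\det G}.$$
The first term on the right is at most $(1-|z|^2)|f'|^2/\cE-\log(1-|z|^2)$, whose integral is at most $2$. By (\ref{trG}) and (\ref{detG}), the left side has integral at most $C_4$. It is a nonnegative subharmonic function. Hence $|y|^2\le C_5\cE$ on a fixed disc whose interior contains the points $z_j$ of every parameter in $\overline W$.

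Let $\dot p=\partial/\partial p^\alpha$, and let $\xi_j$ be as in (\ref{tangent}). Let $c$ be the vector of polynomials of degree less than $kN$ with $c=\xi_jy+O((z-z_j)^N)$ for all $j$. Cauchy's inequalities and the compactness of $\overline W$ in $\cP$ give $\|c\|^2\le C_6\cE$. The section $s=\sum c_ie_i$ satisfies (\ref{tangent}). So by (\ref{second}) and (\ref{upper}),
$$\frac{2\cE}{v}\,\frac{\partial^2v}{\partial p^\alpha\partial\bar p^\alpha}\le C_1C_6\,\cE .$$
Summing over $\alpha$ and using (\ref{weight}), we get $2\Lambda\le dC_1C_6$. The constants $C_1$ and $C_6$ do not depend on $\Lambda$. The choice $\Lambda=dC_1C_6$ thus gives a contradiction. $\BOX$\\

Taking $\ell=\beta=0$ and $\eps$ small, we obtain from Lemma~\ref{start} a first consequence.

\begin{cor}
A connected complete K\"ahler manifold with bounded curvature and nonnegative Ricci curvature has the interpolation property. $\BOX$
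\end{cor}

\section{Metrics and barriers on log canonical pairs}

Let $Y,D,Z$ and $U$ be as in Theorem~\ref{main}. Adding the singular locus of $D$ to $Z$ does not change $U$. By Hironaka's theorem, there is then a composition of blowups $\mu:X\to Y$, an isomorphism over $Y\smallsetminus Z$, with the following properties. The space $X$ is smooth, $\Sigma=\mu^{-1}(D\cup Z)=\sum\Sigma_i$ is a simple normal crossing divisor, and $\mu^{-1}(Z)$ is the support of an effective divisor $E=\sum c_i\Sigma_i$ with $-E$ relatively ample. We identify $U$ with $X\smallsetminus\Sigma$.

Since $(Y,D)$ is log canonical,
$$K_X+\Sigma=\mu^*(K_Y+D)+\sum a_i\Sigma_i,$$
where $a_i\ge0$, and $a_i=0$ unless $\Sigma_i$ is exceptional. Fix $a>0$ with $a_i\le ac_i$ for all $i$.

Let $\omega_0$ be the pullback to $X$ of a large multiple of a K\"ahler form of $Y$, a Fubini--Study form in the projective case. We can choose Hermitian norms on the sections $s_i$ defining $\Sigma_i$, with $|s_i|\le1$, so that the following holds. The function
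$$h=-\sum c_i\log|s_i|^2\ \ge0$$
has $\ddb h=\theta$ on $U$, where $\theta$ is a smooth form on $X$ in the class $2\pi[E]$, and $\omega_1=\omega_0-\theta$ is K\"ahler. For $0<\delta\le1$, put
$$\omega_\delta=\omega_0-\delta\theta=(1-\delta)\omega_0+\delta\omega_1 .$$
Because $Z$ has codimension at least two, $[\theta]\cdot[\omega_0]^{n-1}=0$. Hence
\begin{equation}\label{null}
[\theta]\cdot[\omega_\delta]^{n-1}=O(\delta).
\end{equation}
The forms $\omega_\delta$ are bounded by a fixed multiple of $\omega_1$. So there is a constant $C_0$, independent of $\delta$, such that every $\omega_\delta$-plurisubharmonic function $\varphi$ on $X$ satisfies
\begin{equation}\label{L1}
\int_X|\varphi-\sup\varphi|\,\omega_1^n\le C_0 .
\end{equation}

\begin{prop}\label{metric}
Let $\eps>0$ and let $K\subset U$ be compact. There is an $\eps$-structure $(\omega,\ell,\beta)$ on $U$ with the following two properties.
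\begin{itemize}
\item[\rm (I)] $\omega=\omega_\delta+\ddb\varphi$ for some $\delta\in(0,\frac12]$ and some $\omega_\delta$-plurisubharmonic function $\varphi$ on $X$.
\item[\rm (II)] $\int_K\beta\,\omega_1^n\le1$.
\end{itemize}
\end{prop}

We first recall the metrics of Poincar\'e type. Put
$$\psi_\delta=-\frac2\eps\sum_i\log\big(\lambda-\log|s_i|^2\big),$$
where $\lambda=\lambda(\eps,\delta)\ge1$ is so large that $\omega_\delta+2\,\ddb\psi_\delta\ge\omega_\delta/2$. Then $\omega_P=\omega_\delta+\ddb\psi_\delta$ is a complete K\"ahler metric on $U$ of finite volume, with bounded geometry in quasi-coordinates. Smooth forms on $X$ are bounded with respect to it. Call a function {\em tame} if it is bounded together with all its covariant derivatives. The logarithm of the ratio of $\omega_P^n$ to $e^{\eps\psi_\delta}\prod|s_i|^{-2}\omega_1^n$ is tame, and so are the positive powers of the $|s_i|$.

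We use the following theorem of Cheng--Yau, R.~Kobayashi and Tian--Yau \cite{CY,Ko,TY}. For every tame $F$ there is a tame $u$ such that $\omega=\omega_P+\ddb u$ is uniformly equivalent to $\omega_P$ and $\omega^n=e^{\eps u+F}\omega_P^n$. This metric again has bounded geometry, and $\eps-\Delta$ is bijective on tame functions. Yau's maximum principle and Gaffney's form of Stokes' theorem hold on $(U,\omega)$. By the latter,
\begin{equation}\label{mass}
\int_U\omega^n=[\omega_\delta]^n,\qquad\int_U\alpha\wedge\omega^{n-1}=[\alpha]\cdot[\omega_\delta]^{n-1}
\end{equation}
for every smooth closed $(1,1)$-form $\alpha$ on $X$. The same holds with $\omega_\delta+2\,\ddb\psi_\delta$ in place of $\omega$.\\

\noindent{\bf Proof of Proposition~\ref{metric}:} We use two parameters $\delta\in(0,\frac12]$ and $\tau\in(0,1]$, to be chosen in this order.\\

\noindent{\em Step 1: The metric.}
The equation below is a logarithmic version of the one used by Demailly, Peternell and Schneider \cite{DPS}. By nefness there is a smooth form $\rho\ge-\eps\omega_0/2$ in the class $-2\pi\mu^*c_1(K_Y+D)$. By the $\partial\bar\partial$-lemma there is a smooth volume form $dV_0$ on $X$ such that
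$$dV=\prod|s_i|^{2a_i-2}\,dV_0$$
has Ricci form $\rho$ on $U$. Put
$$\ell=\log\Big(1+\tau\prod|s_i|^{-2a_i}\Big).$$
The theorem just recalled gives a function $\varphi$, with $\varphi-\psi_\delta$ tame, such that $\omega=\omega_\delta+\ddb\varphi$ satisfies
\begin{equation}\label{MA}
\omega^n=e^{\eps\varphi+\ell}\,dV=e^{\eps\varphi}\Big(\tau+\prod|s_i|^{2a_i}\Big)\prod|s_i|^{-2}\,dV_0 .
\end{equation}
Being bounded above, $\varphi$ extends to an $\omega_\delta$-plurisubharmonic function on $X$. This gives (I). Since $\omega_\delta\ge\omega_0/2$, we also have
$$\Ric(\omega)+\ddb\ell=-\eps\omega+\eps\omega_\delta+\rho\ge-\eps\omega .$$

\noindent{\em Step 2: Bounds for the potential.}
We claim that, with constants independent of $\tau$,
\begin{equation}\label{bounds}
\varphi\le C(\eps),\qquad \varphi\ge\psi_\delta-C(\eps,\delta),\qquad \varphi\ge\psi_1-h-C(\eps).
\end{equation}
By (\ref{MA}) and (\ref{mass}), $\int e^{\eps\varphi}dV\le[\omega_\delta]^n$. The first bound follows from this, from (\ref{L1}), and from Jensen's inequality on a fixed ball in $U$.

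For the other two, suppose that $\psi$ is smooth on $U$, that $\varphi-\psi$ is bounded below, and that $\omega'=\omega_\delta+\ddb\psi$ is K\"ahler with
$$\omega'^n\ge c\,e^{\eps\psi}\prod|s_i|^{-2}\,dV_0 .$$
Yau's maximum principle gives a sequence of points along which $\varphi-\psi$ tends to its infimum and $n-\tr_\omega\omega'=\Delta(\varphi-\psi)\ge-o(1)$. By the inequality of the means, $\omega'^n\le(1+o(1))\,\omega^n$ along this sequence. So (\ref{MA}) gives $e^{\eps\inf(\varphi-\psi)}\ge c/2$.

The choice $\psi=\psi_\delta$ proves the second bound. For the third we use Tsuji's trick \cite{Ts} and take $\psi=\psi_1-(1-\delta)h$. Then $\omega'=\omega_1+\ddb\psi_1$ and $\psi\le\psi_1$, so $c$ can be chosen independently of $\delta$. This proves (\ref{bounds}). In particular,
\begin{equation}\label{volK}
\omega^n\ge c(\eps,K)\,\omega_1^n\quad\text{on }K,
\end{equation}
where $c(\eps,K)>0$ is independent of $\delta$ and $\tau$.\\

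\noindent{\em Step 3: Little mass lies near $\Sigma$.}
We claim that for each $\delta$ there is a compact set $K_\delta\subset U$, independent of $\tau$, such that
\begin{equation}\label{tight}
\int_{U\smallsetminus K_\delta}\omega_1\wedge\omega^{n-1}\le\delta .
\end{equation}
Put $\omega''=\omega_\delta+2\,\ddb\psi_\delta$ and $O_M=\{\varphi<2\psi_\delta+M\}$. By (\ref{bounds}),
$$\{2\psi_\delta>C(\eps)-M\}\subset O_M\subset\{\psi_\delta\ge-M-C(\eps,\delta)\}.$$
The two outer sets do not depend on $\tau$. The one on the right is compact in $U$, and those on the left exhaust $U$ as $M\to\infty$. Stokes' theorem on $O_M$ (the comparison principle) gives
$$\int_{O_M}\omega_1\wedge\omega^{n-1}\ge\int_{O_M}\omega_1\wedge\omega''^{\,n-1}.$$
By (\ref{mass}) the two measures have the same total mass on $U$, and the second does not depend on $\tau$. Taking $M$ large proves (\ref{tight}).\\

\noindent{\em Step 4: The barrier.}
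Let $\chi$ be a smooth convex function on the real line with $\chi(x)=0$ when $ax+\log\tau\le-1$, and $\chi(x)=ax+\log\tau$ when $ax+\log\tau\ge1$. Then $0\le\chi'\le a$. Since $\prod|s_i|^{-2a_i}\le e^{ah}$, we have
\begin{equation}\label{ellchi}
\ell\le\log2+\max(ah+\log\tau,0)\le1+\chi(h).
\end{equation}
Given $\delta$, we choose $\tau$ so small that $\chi(h)$ vanishes near $K\cup K_\delta$.

The function $\chi(h)-ah$ is smooth on $X$, being constant near $E$. So $\ddb\chi(h)$ extends to a smooth closed form on $X$ in the class $a[\theta]$. As $\theta=\omega_0-\omega_1$, we can write
$$\Delta\chi(h)=\gamma-\chi'(h)\tr_\omega\omega_1,\qquad
\gamma=\tr_\omega\big(\chi''(h)\,i\partial h\wedge\bar\partial h+\chi'(h)\,\omega_0\big)\ge0 .$$
The function $\gamma$ is the trace of a smooth form on $X$, so it is tame. By (\ref{mass}), (\ref{null}) and (\ref{tight}),
$$\int_U\gamma\,\omega^n=na\,[\theta]\cdot[\omega_\delta]^{n-1}+n\int_U\chi'(h)\,\omega_1\wedge\omega^{n-1}\le C\delta,$$
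with $C$ independent of $\delta$ and $\tau$.

Let $\beta_1$ be the tame solution of $(\eps-\Delta)\beta_1=\gamma/\eps$. The maximum principle gives $\beta_1\ge0$, and Stokes' theorem gives
$$\int_U\beta_1\,\omega^n=\eps^{-2}\int_U\gamma\,\omega^n\le C\delta/\eps^2 .$$
Define
$$\beta=\chi(h)/\eps+\beta_1 .$$
Then $\ddb\beta$ is bounded and $\Delta\beta\le\gamma/\eps+\Delta\beta_1=\eps\beta_1\le\eps\beta$. By (\ref{ellchi}), $\ell\le1+\eps\beta$. So $(\omega,\ell,\beta)$ is an $\eps$-structure.

Finally, $\beta=\beta_1$ on $K$, and (\ref{volK}) gives
$$\int_K\beta\,\omega_1^n\le\frac{C\delta}{\eps^2c(\eps,K)} .$$
This is at most $1$ for $\delta$ small, which proves (II). $\BOX$\\

The metric just constructed depends on $\eps$, and we have no pointwise bound for it as $\eps\to0$. To apply Theorem~\ref{analytic}, we find a starting disc of bounded energy by averaging.\\

\noindent{\bf Proof of Theorem~\ref{main}:} Consider an interpolation problem in $U$. After a translation and an increase of $R$ and $N$, we may assume that the first point is $0$ and that $N\ge2$. Let $p_0$, $f_0$ and $\cB$ be given by Lemma~\ref{start}, and $C_*$ by Theorem~\ref{analytic}.

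By (F1), applied on a slightly larger disc, there is a holomorphic map $F(z,w)$ to $U$, defined for $z$ near $\overline\DD$ and $w$ near $0\in\CC^n$, with $F(z,0)=f_0(z)$ and $\partial_wF(z,0)$ invertible. Put
$$f_w(z)=F\Big(z,\,w\prod_j(z-z_j)^N\Big),$$
where the $z_j$ are the points of $p_0$. Each pair $(p_0,f_w)$ is admissible. We can choose $r>1$, a ball $S$ about $0\in\CC^n$ and a compact set $K\subset U$ with two properties. First, $f_w(\DD_r)\subset K$ for $w\in S$. Second, for $1\le|z|\le r$ the map $w\mapsto f_w(z)$ is injective on $S$, with Jacobian bounded below uniformly in $z$. For such $z$ and every function $u\ge0$ on $K$, the average of $u(f_w(z))$ over $w\in S$ is then at most $C\int_Ku\,\omega_1^n$.

Let $\eps>0$ and take the $\eps$-structure of Proposition~\ref{metric} for this $K$. By (II), the average of $b(f_w)$ over $S$ is at most $C$. Fix a smooth function $\chi_0\ge0$ with compact support in $\DD_r$, equal to $1$ on $\overline\DD$. Extending $\nu$ to $\CC$ as a multiple of area measure, we have
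$$T(f_w)\le\int\chi_0\,\omega(f_w')\,d\nu
=\int\chi_0\,\omega_\delta(f_w')\,d\nu+\int(\chi_0)_{z\bar z}\,(\varphi-\sup\varphi)\circ f_w\,d\nu .$$
The first integral on the right is bounded independently of $\delta$ and $w$. The integrand of the second is supported in $1\le|z|\le r$, so its average over $S$ is bounded by (\ref{L1}).

Hence there is a constant $\cE_0$, {\em independent of $\eps$}, such that $\cE(f_w)\le\cE_0$ for some $w\in S$. We take $\eps=1/(C_*\cE_0)$ and apply Theorem~\ref{analytic} to $(p_0,f_w)$. Lemma~\ref{start}(II) then solves the interpolation problem. $\BOX$

\section{Orbifolds and the two basic fibrations}

A boundary is {\bf standard} if it has the form $B=D+\sum(1-1/m_j)D_j$, where $D$ is reduced, the $D_j$ are distinct prime divisors not in $D$, and the $m_j\ge2$ are integers. An {\bf orbifold disc} in $(Y,B)$ is a holomorphic map $f$ from a disc to the smooth locus of $Y\smallsetminus D$, not contained in any $D_j$, such that $f^*D_j$ is divisible by $m_j$ for each $j$. This is the most restrictive of the notions in \cite{Ca11}, so the results below apply to each of the orbifold Kobayashi pseudodistances defined there.

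\begin{theorem}\label{orb}
Let $(Y,B)$ be a projective log canonical pair with $B$ standard and $-(K_Y+B)$ nef. Assume that $\Gamma=\sum D_j/m_j$ is $\QQ$-Cartier, as is the case when $Y$ is $\QQ$-factorial. Let $Z$ be an algebraic subset of codimension at least two containing the singular locus of $Y$. Then every interpolation problem with germs in $Y\smallsetminus(Z\cup B_{red})$ is solved by an orbifold disc that misses $Z$.
\end{theorem}

\pf We use a compactified Seifert $\CC^*$-bundle, cf.\ \cite{Kol}. Let
$$\pi:\hat Y={\bf Proj}_Y\bigoplus_{i,l\ge0}{\mathcal O}_Y(\lfloor l\Gamma\rfloor)\,x^iy^l\longrightarrow Y,$$
and let $\hat D$ be the reduced divisor made up of $\pi^{-1}(D)$ and the two sections $x=0$ and $y=0$.

Locally on $Y$, write $r\Gamma={\rm div}(u)$, and let $Y'\to Y$ be the normalized cyclic covering given by $u^{1/r}$. In codimension one it ramifies only over the $D_j$, with index $m_j$. So $K_Y+B$ pulls back to $K_{Y'}+D'$, where $D'$ is the reduced preimage of $D$. Over this open set, $\hat Y$ is the quotient of $Y'\times\PP^1$ by the covering group, acting faithfully by rotations on $\PP^1$. This action is free in codimension one. The relative form $d\log(y/x)$ therefore gives
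$$K_{\hat Y}+\hat D\sim_\QQ\pi^*(K_Y+B),$$
and $(\hat Y,\hat D)$ is log canonical by \cite[Proposition~5.20]{KM}. The same description shows that $\pi$ is equidimensional, that $\pi^*D_j$ is divisible by $m_j$, and that $\pi$ is a $\PP^1$-bundle over $Y\smallsetminus(Z\cup B_{red})$.

Lift the germs to $\hat Y\smallsetminus\hat D$. Apply Theorem~\ref{main} to $(\hat Y,\hat D)$, removing $\pi^{-1}(Z)$ and the singular locus of $\hat Y$. The composition of the resulting disc with $\pi$ is the required orbifold disc. $\BOX$\\

To pass from minimal models to smooth ones, we use the following observation. Let $X\dashrightarrow Y$ be the result of a minimal model program for a smooth projective pair $(X,B_X)$, and let $B$ be the image of $B_X$. The inverse map contracts no divisor. So it is an open immersion $Y\smallsetminus Z\hookrightarrow X$ for some $Z$ of codimension at least two, and $B_X$ restricts to $B$ on this open set. An orbifold disc in $(Y,B)$ that misses $Z$ is thus an orbifold disc in $(X,B_X)$.

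\begin{cor}\label{kzero}
Let $V=X\smallsetminus D$, where $X$ is a projective manifold and $D$ is a simple normal crossing divisor. Suppose either that $K_X+D$ has numerical Kodaira dimension zero, or that $\kappa(K_X+D)=0$ and $(X,D)$ has a good minimal model. Then a dense Zariski open subset of $V$ has the interpolation property, and $d_V\equiv0$.
\end{cor}

\pf In both cases $(X,D)$ has a log canonical minimal model $(Y,D_Y)$ with $K_Y+D_Y$ numerically trivial. In the first case this is Gongyo's theorem \cite{Go}. By Theorem~\ref{main}, the open subset $U=Y\smallsetminus(D_Y\cup Z)$ of $V$ has the interpolation property. Since $d_V\le d_U=0$ on $U\times U$ and $d_V$ is continuous, $d_V\equiv0$. $\BOX$

\begin{cor}\label{fibers}
Let $(X,B_X)$ be a smooth projective standard orbifold that is not of general type. If $K_X+B_X$ is pseudoeffective, assume that the pair has a good minimal model. Let $F$ be a general fiber of its Iitaka fibration in that case, and of a Mori fibration of the pair otherwise. Then every interpolation problem with germs in a suitable dense Zariski open subset of $F$ is solved by an orbifold disc of $(X,B_X)$ lying in $F$. In particular, the orbifold Kobayashi pseudodistance vanishes on that subset.
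\end{cor}

\pf We use \cite{BCHM} if $K_X+B_X$ is not pseudoeffective, and the hypothesis otherwise. In both cases we obtain a $\QQ$-factorial log canonical model $(Y,B)$ on which the fibration is a morphism. On a general fiber, $B$ restricts to a standard log canonical boundary, $-(K_Y+B)$ restricts to an ample or a numerically trivial divisor, and $Z$ has codimension at least two. So Theorem~\ref{orb} applies to this fiber. $\BOX$

\section{Remarks on special varieties}

Granting good minimal models, a special projective orbifold is birationally a tower of the fibrations in Corollary~\ref{fibers}, see \cite{Lu,Ca11}. We have shown that the Kobayashi pseudodistance vanishes along the general fibers at each level of the tower. To conclude that it vanishes on the total space, it would suffice to lift large orbifold discs through each fibration.

We have not proved such a lifting theorem. Theorem~\ref{analytic} deforms a disc in all directions, and it does not keep the projection of the disc to the base fixed. If one uses only vertical variations, the derivative $f'$ in Step~5 is no longer a combination of the frame. One then needs to control how the metrics of Proposition~\ref{metric} vary from fiber to fiber, uniformly in $\eps$.

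Two other questions are left open. Our discs come with no local bound that is independent of $R$, so we do not obtain entire curves through the prescribed points. We also say nothing about the converse implication, that $d_V\equiv0$ forces $V$ to be special, which is a weak form of Lang's conjecture.

\end{document}
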